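# Which Orlicz–Lorentz sequence spaces embed into L₁?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize, in terms of $M$ and $a$, the Orlicz–Lorentz spaces $\ell_{M,a}$ that embed into $L_1$. This answers a question of Prochno. We also show that his embedding theorem needs only one of its three hypotheses. In contrast with Orlicz spaces and Lorentz spaces, a 2-concave Orlicz–Lorentz space need not embed into $L_1$. A related argument gives a Banach space that embeds into every $L_p$, $p<1$, but not into $L_1$, which answers a problem of Kwapień.

## 1. Introduction

Let $M:[0,\infty)\to[0,\infty)$ be an Orlicz function, that is, a convex function vanishing exactly at $0$. Let $a_1\ge a_2\ge\dots>0$. For a finitely supported real sequence $x$, with $x^*$ the nonincreasing rearrangement of $|x|$, put
$$\rho(x)=\sum_iM(a_ix_i^*),\qquad \|x\|=\inf\{\lambda>0:\rho(x/\lambda)\le1\}.$$
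This norm defines $\ell^n_{M,a}$ on $\mathbb R^n$ and, by completion, $\ell_{M,a}$.

Let $c_1(E)$ be the least distortion of a linear embedding of $E$ into $L_1$. The space $\ell_{M,a}$ embeds into $L_1$ if and only if $\sup_nc_1(\ell^n_{M,a})<\infty$ [LP]. A sequence space is *2-concave* with constant $\kappa$ if always $(\sum_j\|x^j\|^2)^{1/2}\le\kappa\|(\sum_j|x^j|^2)^{1/2}\|$. Put
$$Qx(k)=\Big(\frac1k\sum_{i>k}x_i^{*2}\Big)^{1/2}.$$

### Known results

An Orlicz sequence space embeds into $L_1$ exactly when it is 2-concave (Bretagnolle and Dacunha-Castelle [BD]; see also [S2]). Schütt [S1] proved the corresponding characterization for Lorentz spaces. Symmetric subspaces of $L_1$ are averages of 2-concave Orlicz spaces (Dacunha-Castelle; Kwapień and Schütt [KS]), but this does not say for which $M$ and $a$ such an average exists.

For Orlicz–Lorentz spaces, the best result I know is due to Prochno [P]. It bounds $c_1(\ell^n_{M,a})$ under three hypotheses, for some $1<p<2$ and $0<\epsilon<p-1$:

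1. $M(t)/t^{p-\epsilon}$ is nonincreasing;
2. $\big\|\big((\frac1k\sum_{i\le k}x_i^{*p})^{1/p}\big)_k\big\|\le C_1\|x\|$ for all $x$;
3. $\|Qx\|\le C_2\|x\|$ for all $x$.

That paper closes by asking for a complete characterization.

### New results

The first theorem removes hypotheses 1 and 2. It also shows that, under hypothesis 1, hypothesis 3 is necessary.

**Theorem 1.** *Let $E=\ell^n_{M,a}$ have 2-concavity constant $\kappa$, and let $H=\sup_{x\neq0}\|Qx\|/\|x\|$.*

*(a) $c_1(E)$ is bounded by a function of $H$ alone. If $M(t)/t^2$ is nonincreasing, then $c_1(E)\le C(1+H)$ with $C$ absolute.*

*(b) Always $\kappa\le\sqrt2\,c_1(E)$. If $M(t)/t^q$ is nonincreasing for some $q<2$, then $H$ is bounded by a function of $q$ and $\kappa$.*

The main theorem makes no assumption on $M$ or $a$. Let $\mathbb D=\{1,2,4,\dots\}$. For a pair $P=(k,t)=(k_P,t_P)$, put
$$m(P)=kt^2,\qquad g(P)=kM(a_kt),\qquad F(P)=\frac{g(P)}{m(P)}=\frac{M(a_kt)}{t^2}.$$
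We call $k$ the *column* and $m(P)$ the *mass* of $P$. The pair is a *point* if $k\in\mathbb D$ and $t\in2^{\mathbb Z/2}$. Given $R\ge2$ and a summable nonnegative sequence $h=(h_k)_{k\in\mathbb D}$, a point is *admissible* if $h_k<g(P)\le1/R$.

Consider the following conditions, where "almost" monotone means monotone up to a constant factor.

**(A)** $M(t)/t^2$ is almost decreasing near $0$, and $a_kk^{1/2-\epsilon}$ is almost increasing for some $\epsilon>0$.

**(B)** There are $R,h$ such that, for admissible $P,P_1,\dots,P_r$ with $k_{P_1}<\dots<k_{P_r}\le k_P$,
$$\sum_i m(P_i)\le m(P)\quad\Longrightarrow\quad\sum_i g(P_i)\le R\,g(P).$$

**(C)** There are $R,h$ with the following property. Let $P$, $P_i=(k_i,t_i)$ and $P_i'=(k_i',t_i)$, $i\le r$, be admissible, with $t_i\ge t_P$ and $a_{k_i'}\le a_{k_i}/R$. If the intervals $[m(P_i),m(P_i')]$ are disjoint and lie in $[m(P),\infty)$, then
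$$\sum_iF(P_i)\le R\,F(P).$$

Thus (C) is a packing condition on the places where the weight drops. Both (B) and (C) persist when $R$ or $h$ is increased.

**Theorem 2.** *The following are equivalent.*

*(i) $\ell_{M,a}$ embeds into $L_1$.*

*(ii) $\ell_{M,a}$ embeds into $L_p$ for some $0<p\le1$.*

*(iii) $\ell_{M,a}$ is 2-concave and (C) holds.*

*(iv) (A), (B) and (C) hold.*

For constant weights (C) is vacuous, so we recover the theorem of [BD]. By Theorem 1, 2-concavity also suffices when $M(t)/t^q$ is nonincreasing for some $q<2$, as it is for the Lorentz spaces with exponent $q<2$. In general (C) cannot be dropped.

**Theorem 3.** *There is a 2-concave space $\ell_{M,a}$ that embeds into no $L_p$, $0<p\le1$.*

Kwapień [Kw] asked whether every Banach space that embeds into $L_0$ embeds into $L_1$. Kalton [Ka] showed that $X$ embeds into $L_1$ if and only if $\ell_1(X)$ embeds into $L_0$. Koldobsky [Ko] gave a counterexample to the isometric version. I know of no earlier solution of the isomorphic problem. The last theorem solves it, and shows that (ii)⇒(i) is not a general fact.

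**Theorem 4.** *There is a Banach space with a 1-unconditional basis that embeds into $L_p$ for every $0<p<1$, and hence into $L_0$, but not into $L_1$.*

Several ingredients of the proofs are classical. Embedding by infinitely divisible laws goes back to [BD]. The sampling estimates in Lemma 5 are variants of estimates in [KS, S1]. Section 4 uses a change of density in the style of Nikishin and Maurey, and summable exceptional sequences as in the theory of Musielak–Orlicz spaces.

## 2. Tools

Operations on vectors are coordinatewise. "Decreasing vector" means nonnegative, nonincreasing and finitely supported. Write $1_k$ for the indicator of $\{1,\dots,k\}$ and $\|\cdot\|_M$ for the norm with $a\equiv1$. Put $K(u)=\min(u,u^2)$.

By convexity, $M(\alpha t)-M(\beta t)$ is nondecreasing in $t$ when $\alpha\ge\beta$. Hence $\rho(x)=\max_\pi\sum_iM(a_i|x_{\pi(i)}|)$. In particular $\|ax\|_M\le\|x\|$, and $\rho(x\vee y)\le\rho(x)+\rho(y)$ for $x,y\ge0$. For decreasing $x$, Cauchy condensation gives
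$$\rho(x)\le\sum_{k\in\mathbb D}g(k,x_k)\le2\rho(x).\tag{1}$$

For independent random variables $Z_i\ge0$ we have, with absolute constants,
$$\mathbb E\min\Big(1,\sum Z_i\Big)\approx\min\Big(1,\sum\mathbb E\min(1,Z_i)\Big).\tag{2}$$
The upper bound is clear. The lower bound follows from $\min(1,u)\approx1-e^{-u}$ and $\prod\mathbb Ee^{-Z_i}\le\exp(-\sum\mathbb E(1-e^{-Z_i}))$.

Let $\delta_i$ be independent Bernoulli variables of mean $1/k$, and define
$$\psi_{k,\tau}(x)=k\,\mathbb E\,K(\|\delta x\|_2/\tau).$$
This function is symmetric and monotone in $|x|$. Since $K(\sqrt u)$ is concave, it is subadditive on disjointly supported vectors. For $\lambda\ge1$ it satisfies $\lambda\psi(x)\le\psi(\lambda x)\le\lambda^2\psi(x)$.

**Lemma 5.** *With absolute constants,*
$$\psi_{k,\tau}(x)\le\sum_{i\le k}\big[K(x_i^*/\tau)+K(Qx(i)/\tau)\big],\tag{3}$$
$$\tau^2\psi_{j,\tau}(t1_k)\le\min\big(kt^2,\ kt\tau,\ \sqrt{jk}\,t\tau\big),\tag{4}$$
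$$\psi_{k,\tau}(x)\gtrsim\int_1^\infty\min\Big(k,\sum_i\min\Big(1,\frac{x_i^2}{s^2\tau^2}\Big)\Big)ds\ge\sum_{i\le k}K(x_i^*/\tau).\tag{5}$$
*If $\Psi$ is a finite positive combination of functions $\psi_{k,\tau}$, there is a linear map $T:\mathbb R^n\to L_1$ with $\|Tx\|_1\approx\inf\{\lambda>0:\Psi(x/\lambda)\le1\}$.*

*Proof.* For (3), split off each of the $k$ largest coordinates by subadditivity. By Jensen's inequality the rest contributes at most $kK(Qx(k)/\tau)$, and $Qx$ is nonincreasing.

The first two bounds in (4) follow from subadditivity, and the third from $K(u)\le u$ and Jensen's inequality. For (5), use (2) and
$$K(u)\le\int_1^\infty\min(1,u^2/s^2)\,ds\le2K(u).$$

On $\mathbb R^n$ we can write $\Psi(x)=\int K(\|xy\|_2)\,d\gamma(y)$ for a finitely supported measure $\gamma$. Let $(y^l)$ be a Poisson process of intensity $\gamma$, and let $\varepsilon_i$ be independent signs. Set
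$$Tx=\sum_i\varepsilon_ix_i\Big(\sum_l|y_i^l|^2\Big)^{1/2}.$$
Put $f(y)=\|xy\|_2$ and $S=(\sum_lf(y^l)^2)^{1/2}$. Khintchine's inequality gives $\|Tx\|_1\approx\mathbb ES$. If $\Psi(x)=1$, then
$$\mathbb ES\le\int_{f>1}f\,d\gamma+\Big(\int_{f\le1}f^2d\gamma\Big)^{1/2}\le2.$$
By the Mecke formula and Jensen's inequality,
$$\mathbb ES=\int_{f>0}\mathbb E\frac{f^2}{\sqrt{f^2+S^2}}\,d\gamma\ge\int\frac{f^2}{f+2}\,d\gamma\ge\frac13.\qquad∎$$

Write $y\preceq x$ if $\sum_{i>k}y_i^{*2}\le\sum_{i>k}x_i^{*2}$ for every $k\ge0$. Consider the property
$$y\preceq x\quad\Longrightarrow\quad\|y\|\le B\|x\|.\tag{T}$$
Every $y$ supported in $\{1,\dots,k\}$ satisfies $y\preceq k^{-1/2}\|y\|_21_k$.

*2-concavity implies (T) with $B=\kappa$.* Increase $y_1^*$ until $\|y\|_2=\|x\|_2$. By the Hardy–Littlewood–Pólya theorem, $x^2$ is then a convex combination of permutations of $y^2$.

*The bound $\|Qx\|\le H\|x\|$ implies (T) with $B=1+3H$.* Indeed, $y_1^*\le x_1^*+Qx(1)$ and $y^*_{2k+1}\le y^*_{2k}\le Qx(k)$.

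Let $\mathcal I_n=[M^{-1}(1/n),M^{-1}(1)]$ and $\mathcal I_\infty=(0,M^{-1}(1)]$.

**Lemma 6.** *Suppose (T) holds in dimension $n\le\infty$. Then $M(t)/t^2$ is almost decreasing on $\mathcal I_n$, with a constant depending only on $B$. If $n=\infty$, then (A) holds.*

*Proof.* Put $\phi(k)=\|1_k\|$ and $\mu(k)=\|1_k\|_M=1/M^{-1}(1/k)$. By (T), $\phi(j)/\sqrt j\le B\phi(k)/\sqrt k$ for $j\le k$. With $L=\lceil4B^2\rceil$ and $Lk\le n$, we get
$$2\phi(k)\le\phi(Lk)\le\phi(k)+a_k\mu(Lk).$$
Hence $a_k\mu(k)\le\phi(k)\le La_k\mu(k)$, and $\mu(k)/\sqrt k$ is almost increasing for integers $k\le n/L$. This extends to real $k\in[1,n]$, because $\mu$ increases and $\mu(k)/k$ is nonincreasing. Since $M(t)/t^2=\mu(k)^2/k$ at $t=1/\mu(k)$, the first claim follows.

Let $n=\infty$ and $b_k=a_k\sqrt k$. Then $b_k\approx(\phi(k)/\sqrt k)(k/\mu(k))$ is almost increasing. Take $k=2^Nj$, and let $y_i=i^{-1/2}$ for $j<i\le k$ and $y_i=0$ otherwise. Averaging the first $k$ coordinates in $\ell_M$, and then using (T), gives
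$$Nb_j\frac{\mu(k)}k\lesssim\frac{\mu(k)}k\sum_ia_iy_i\le\|ay\|_M\le\|y\|\lesssim\sqrt N\,\frac{\phi(k)}{\sqrt k}\approx\sqrt N\,b_k\frac{\mu(k)}k.$$
So for a fixed large $N$ we have $b_{2^Nj}\ge2b_j$ for all $j$. Iterating gives $b_k\gtrsim(k/j)^\epsilon b_j$ for $j\le k$. ∎

**Regularization.** Suppose $M(t)/t^2$ is almost decreasing on $\mathcal I_n$. Put
$$M_1(t)=\sup_{\theta\in\mathcal I_n}M(\theta)K(t/\theta),\qquad\widetilde M(t)=\int_0^1M_1(ts)\frac{ds}s.$$
Then $\widetilde M$ is an Orlicz function, $\widetilde M(t)/t^2$ is nonincreasing, and $\widetilde M\approx M$ on $\mathcal I_n$.

Any function $\widetilde M\approx M$ on $\mathcal I_n$ with $\widetilde M(t)/t$ nondecreasing has an equivalent Luxemburg functional in dimension $n$. To see this, let $z\ge0$ and $\sum M(z_i)=1$. Then $\sum\widetilde M(z_i)\lesssim1$. Also, the coordinates of $\min(2z,M^{-1}(1))$ lying in $\mathcal I_n$ contribute at least $1$ to its $M$-modular, so $\sum\widetilde M(2z_i)\gtrsim1$.

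## 3. Proof of Theorem 1

**(a)** By Lemma 6 and regularization, it suffices to treat the case where $M(t)/t^2$ is nonincreasing. Then $M(t)/t$ is quasiconcave, so it is within a factor $2$ of a nondecreasing concave function. Polygonal approximation gives a finite positive sum
$$M_0(t)=\sum_lc_lK(t/\theta_l)$$
with $M_0\approx M$ on $\mathcal I_n$, with absolute constants.

For integers $r$ with $a_n/2<2^r\le a_1$, let $n_r=\#\{i\le n:a_i\ge2^r\}$. Put $\Psi=\sum_{r,l}c_l\psi_{n_r,2^{-r}\theta_l}$. By (3), (5) and the bound $\sum_{2^r\le a_i}M_0(2^rt)\le2M_0(a_it)$,
$$\sum_iM_0(a_ix_i^*/2)\lesssim\Psi(x)\le2\sum_i\big[M_0(a_ix_i^*)+M_0(a_iQx(i))\big].$$
Lemma 5 gives $\|x\|\lesssim\|Tx\|_1\lesssim\|x\|+\|Qx\|$.

**(b)** Suppose $\|x\|\le\|Tx\|_1\le D\|x\|$, and let $f_i$ be the images of the unit vectors. Khintchine's inequality gives
$$\|x\|\le\Big\|\Big(\sum x_i^2f_i^2\Big)^{1/2}\Big\|_1\le\sqrt2D\|x\|.$$
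The middle expression is 2-concave with constant $1$, by the reverse Minkowski inequality. Thus $\kappa\le\sqrt2D$. The same argument gives 2-concavity from an embedding into $L_p$, $p<1$.

Now let $M(t)/t^q$ be nonincreasing. For $s\ge0$ with $2^{s+1}\le n$, let $\Delta_s=[2^s,2^{s+1})\cap\mathbb N$. For $\xi\ge0$ indexed by these $s$ and extended by zero, put
$$J\xi=\sum_s2^{-s/2}\xi_s1_{\Delta_s},\qquad(S\xi)_s=\xi_{s+1}.$$
Suppose $z$ is supported on the blocks and $\|z1_{\Delta_s}\|_2\le\xi_s$ for all $s$. Averaging $z^2$ over permutations within the blocks gives $\|z\|\le\kappa\|J\xi\|$. Each $JS^j\xi$ is a rearrangement of such a $z$, so $\|JS^j\xi\|\le\kappa\|J\xi\|$.

The least nonincreasing majorant of $J\xi$ is at most $\sum_{j\ge0}2^{-j/2}JS^j\xi$. Choose $j_0$ with $\kappa\sum_{j\ge j_0}2^{-j/2}\le1/2$. Absorbing the tail of the series gives
$$\|J\xi\|\le2j_0\max_{0\le j<j_0}\|aJS^j\xi\|_M.\tag{6}$$

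Suppose $\xi$ is supported on one residue class modulo $N$. The vectors $JS^j\xi$, $1\le j\le N$, are disjointly supported. Their sum divided by $\sqrt N$ is again a rearrangement of a vector $z$ as above, since $\sum_{j\ge1}|\Delta_{s-j}|<|\Delta_s|$.

Apply (6) to the shifts of $\xi$. It shows that at least $\lfloor N/j_0\rfloor$ of these indices $j$ satisfy $\|aJS^j\xi\|_M\ge\|JS^N\xi\|/(2\kappa j_0)$. Our assumption on $M$ gives $\|\sum z_j\|_M^q\ge\sum\|z_j\|_M^q$ for disjointly supported $z_j$. Therefore
$$\lfloor N/j_0\rfloor^{1/q}\|JS^N\xi\|\le2\kappa^2j_0\sqrt N\,\|J\xi\|.$$
Fix $N=N(q,\kappa)$ so that this gives $\|JS^N\xi\|\le\frac12\|J\xi\|$. Iterate, and then sum over the residue classes. For every $\xi\ge0$ we obtain
$$\|JS^j\xi\|\le\kappa N2^{-\lfloor j/N\rfloor}\|J\xi\|.$$

Finally, for decreasing $x$ take $\xi_s=2^{s/2}x_{2^{s+1}}$, so that $J\xi\le x$. For $2^s\le i<2^{s+1}$ we have $Qx(i)^2\le x_i^2+2^{1-s}\sum_{r\ge s}\xi_r^2$. Hence $Qx\le x+\sqrt2\sum_{j\ge0}JS^j\xi$, which bounds $H$. ∎

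## 4. Theorem 2: necessity

Whenever (A) holds, we regularize and assume that $M(t)/t^2$ is nonincreasing. This gives an equivalent norm. It changes $g$ and $F$ by bounded factors where $g\le1$, so it does not affect (B) or (C).

Put $G(k,t)=\rho(t1_k)=\sum_{j\le k}g(j,t)/j$. Since $M(\lambda t)\le\lambda^2M(t)$ for $\lambda\ge1$, condition (A) gives a constant $\Gamma$ with
$$g(j,t)\lesssim(j/k)^{2\epsilon}g(k,t)\quad(j\le k),\qquad g\le G\le\Gamma g.\tag{7}$$

A *selection* $\Sigma$ is a finite set of points in distinct columns. For a function $u$ on points, write $u(\Sigma)=\sum_{P\in\Sigma}u(P)$. Put $x_\Sigma=\max_{P\in\Sigma}t_P1_{k_P}$. By (1) and (7),
$$\tfrac12g(\Sigma)\le\rho(x_\Sigma)\le\Gamma g(\Sigma).\tag{8}$$

It suffices to prove (B) or (C) for columns $k\le n$, with $R$ and $\sum_kh_k^{(n)}$ bounded independently of $n$. Indeed, take a coordinatewise subsequential limit $h$ of the $h^{(n)}$. It is summable, and finitely many strict inequalities $g(P)>h_k$ remain true with some $h^{(n)}$ in place of $h$.

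The implication (i)⇒(ii) is trivial.

### (ii)⇒(iii)

Section 3 gives 2-concavity, and Lemma 6 then gives (A). We prove (C). Suppose $\|x\|\le\|Tx\|_p\le D\|x\|$, and fix $n\ge2$.

*Step 1: a random Orlicz modular.* Let $\xi\in\mathbb R^n$ be the $p$-stable vector with characteristic function $\exp(-\|Tx\|_p^p)$. Then $\langle\xi,x\rangle$ is distributed as $\|Tx\|_p\zeta$, where $\zeta$ is standard symmetric $p$-stable. Put
$$A(t)=\frac1n\sum_j\min(1,t^2\xi_j^2),\qquad W(x)=\sum_iA(x_i).$$
Let $V=\sum_i\varepsilon_ix_i\xi_{\pi(i)}$, with independent random signs and a uniform random permutation. Given $\varepsilon$ and $\pi$, the variable $V$ is distributed as $c\zeta$ for some $c\in[\|x\|,D\|x\|]$.

Now condition on $\xi$. The sum $S=\sum_i\min(1,x_i^2\xi_{\pi(i)}^2)$ has mean $W$ and second moment at most $W+2W^2$. Chebyshev's inequality in the signs gives $\mathbb P(|V|>1\mid\xi)\le\min(1,W)$. If $W\ge1$, apply the Paley–Zygmund inequality first to $S$ and then to $V^2$. This gives $\mathbb P(V^2\ge W/4\mid\xi)\ge1/144$.

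Consequently, with $c_0=\mathbb P(|\zeta|>1)$,
$$\mathbb E\min(1,W(x))\ge c_0\qquad(\|x\|\ge1),\tag{9}$$
$$\mathbb P(W(x)\ge\lambda)\le144\,\mathbb P\big(2D\|x\||\zeta|\ge\sqrt\lambda\big)\qquad(\lambda\ge1).\tag{10}$$
Put $w(k,t)=\min(1,kA(t))$. As in (8),
$$\min(1,W(x_\Sigma))\le w(\Sigma)\le2W(x_\Sigma).$$

*Step 2: change of density.* Let $\bar w$ be a convex combination of random variables $w(\Sigma)$ with $g(\Sigma)\le2$. View its coefficients as the law of a random selection. Since $g$ and $w$ are additive, we may make the choices in different columns independent. The mean of $w(\Sigma)$ is still $\bar w$, and the mean of $g(\Sigma)$ is at most $2$.

With probability at least $3/4$, we have $g(\Sigma)\le8$. For fixed $\xi$, the variance of $w(\Sigma)$ is at most $\bar w$. So if $\bar w\ge16$, then $w(\Sigma)\ge\bar w/2$ with probability at least $3/4$. By Fubini's theorem, (8) and (10), there is $\lambda\ge16$, independent of $n$ and $\bar w$, such that
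$$\mathbb P(\bar w\ge\lambda)\le2\sup_{g(\Sigma)\le8}\mathbb P\big(W(x_\Sigma)\ge\lambda/4\big)\le c_0/2.$$

The set $\{\theta:0\le\theta\le1,\ \mathbb E\theta\ge1-c_0/2\}$ is convex and weak\* compact in $L_\infty$. For each $\bar w$ it contains $\theta=1_{\{\bar w<\lambda\}}$, which satisfies $\mathbb E\theta\bar w\le\lambda$. By the minimax theorem, a single $\theta$ satisfies this for all $\bar w$.

Put $\tilde g(P)=\mathbb E\,\theta w(P)$. Using also (8) and (9), we have
$$g(\Sigma)\le2\Rightarrow\tilde g(\Sigma)\le\lambda,\qquad g(\Sigma)\ge2\Rightarrow\tilde g(\Sigma)\ge c_0/2.\tag{11}$$

*Step 3: exceptional points.* Consider only points with $g\le1$. A selection of points satisfying $\tilde g>\lambda g$ has $g(\Sigma)<1$. Otherwise it has a subselection with total $g$ in $[1,2]$, which contradicts (11). In the same way, using $[2,3]$, a selection of points satisfying $\tilde g<c_0g/6$ has $g(\Sigma)<2$.

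Let $h_k$ be the supremum of $g$ over points of these two kinds in column $k$, or $0$ if there are none. Then $\sum h_k\le3$, and every admissible point satisfies
$$c_0g(P)/6\le\tilde g(P)\le\lambda g(P).\tag{12}$$

*Step 4: packing.* The function $\alpha(t)=A(t)/t^2$ is nonincreasing, and
$$\tilde F(P):=\tilde g(P)/m(P)=\mathbb E\,\theta\min\big(1/m(P),\alpha(t_P)\big).$$
Take a configuration as in (C). The sets $(1/m(P_i'),1/m(P_i)]\cap(0,\alpha(t_i)]$ are disjoint subsets of $(0,\min(1/m(P),\alpha(t_P))]$. Comparing lengths gives
$$\sum_i\big(\tilde F(P_i)-\tilde F(P_i')\big)\le\tilde F(P)\le\lambda F(P).$$
Convexity of $M$ gives $F(P_i')\le F(P_i)/R$. Take $R=12\lambda/c_0$. By (12), the $i$-th summand is at least $c_0F(P_i)/12$. This proves (C). ∎

### (iii)⇒(iv)

Lemma 6 gives (A), so we need only prove (B). Consider the compact set of pairs $(y,u)$ of decreasing vectors in $\mathbb R^n$ with $y\preceq u$ and $\rho(u)\le2\Gamma$. By (T) and (1), on this set
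$$\sigma(y):=\sum_{k\in\mathbb D}g(k,y_k)\le\Lambda,$$
with $\Lambda$ independent of $n$. Choose $(y,u)$ maximizing $\sigma(y)-(\Lambda/\Gamma)\rho(u)$. The maximum is nonnegative, so $\rho(u)\le\Gamma$. Put $h_k=2g(k,y_k)$.

Let $\Sigma=\{P_i\}$ and $P$ be as in (B), and put $u'=t_P1_{k_P}$. Then $x_\Sigma\preceq u'$ and $\rho(u')\le\Gamma g(P)\le\Gamma$. All these vectors are decreasing, and $M(\sqrt{\cdot})$ is subadditive. Hence
$$y\vee x_\Sigma\preceq\sqrt{u^2+u'^2},\qquad\rho\big(\sqrt{u^2+u'^2}\big)\le\rho(u)+\rho(u')\le2\Gamma.$$
Admissibility of the $P_i$ and maximality of $(y,u)$ now give
$$\tfrac12g(\Sigma)\le\sigma(y\vee x_\Sigma)-\sigma(y)\le\Lambda g(P).\qquad∎$$

## 5. Theorem 2: sufficiency

Assume (iv), with $M$ regularized and with common $R,h$ in (B) and (C). We may take all $h_k>0$. Constants in this section may depend on $M,a,R,h$, but not on $n$.

### The relevant region

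Let $e_k'$ be the least $t\in2^{\mathbb Z/2}$ with $g(k,t)>h_k$. Then $g(k,e_k')\le2h_k$, so $e'_k\to0$ by (7). Put $e_k=\max_{j\ge k}e_j'$. By (7) again, $\sum_{k\in\mathbb D}G(k,e_k)<\infty$.

Let $\eta=1/(2R^2)$, and choose $k_0\in\mathbb D$ with $\sum_{k\ge k_0}G(k,e_k)\le\eta/8$. Define the sets of points
$$V=\{(k,t):k\ge k_0,\ t\ge e_k\},\qquad U=\{P\in V:G(P)\le\eta\}.$$
All points of $U$ are admissible. Doubling $k$, or multiplying $t$ by $\sqrt2$, multiplies $g$ and $G$ by at most $2$.

If $q,P\in V$ and at least one of them is in $U$, then
$$k_q\le k_P,\quad m(q)\le m(P)\quad\Longrightarrow\quad g(q)\le Rg(P).\tag{13}$$
For $q\in U$, either (B) applies or $g(P)>1/R\ge g(q)$. For $P\in U$, climb from $(k_q,e_{k_q})$ to $q$ one step at a time. At each stage (B) gives $g\le Rg(P)\le1/(2R)$, so the next point is still admissible.

Write $q\lhd P$ if $t_q\ge t_P$ and $m(q)\ge m(P)$. For $q,P\in U$,
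$$q\lhd P\quad\Longrightarrow\quad F(q)\le RF(P).\tag{14}$$
If $k_q\ge k_P$, this holds because $F$ is nonincreasing in both variables. Otherwise let $P'$ have column $k_P$ and mass $m(q)$. Then (13) gives $F(q)\le RF(P')\le RF(P)$.

### Construction

Fix $n\ge k_0$, and let $U_n$ be the finite set $U\cap\{k\le n\}$. Partition it into cells indexed by $(r,l)\in\mathbb Z^2$, according to
$$2^r\le a_k<2^{r+1},\qquad2^l\le M(2^rt)/t<2^{l+1}.$$
On the cell $(r,l)$ we have $t_PF(P)\approx2^l$. The *corner* of a nonempty cell is $p=(\max k,\min t)$, with both extrema taken over the cell. Since $e_k$ and $G$ are monotone, the corner belongs to the cell.

For a corner $p$, let $k^+$ be the least dyadic $k\ge k_p$ such that
$$a_k\le a_{k_p}/R\qquad\text{or}\qquad G(2k,t_p)>\eta.$$
It exists by (7). Put $p^+=(k^+,t_p)$. Then $p^+\in U$. By (A) and minimality, $a_{k^+}\approx a_{k_p}$, and therefore $F(p^+)\approx F(p)$.

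Go through the corners in order of nonincreasing $t_p$. Select $p$ if
$$F(p)>\sum\{F(q):q\text{ already selected},\ m(q^+)\ge m(p)\}.$$
With sums over the selected corners, define
$$\nu=\sum_pF(p)\delta_{p^+},\qquad\Psi=\sum_pF(p)\,t_p^2\,\psi_{k_{p^+},t_p}.$$
By the selection rule, every corner $p$, selected or not, satisfies
$$\nu\{q:q\lhd p\}\ge F(p).\tag{15}$$

We claim that, conversely,
$$\nu\{q:q\lhd P\}\lesssim F(P)\qquad(P\in U).\tag{16}$$
Among the selected corners with $p^+\lhd P$, take the last one, $p_1$. Delete it together with all $q$ satisfying $m(q^+)\ge m(p_1)$. The deleted weight is at most $2F(p_1)$. Repeat with the remaining corners to obtain $p_1,\dots,p_N$, where $m(p_{i+1}^+)<m(p_i)$. It suffices to bound $\sum F(p_i)$.

By (14), each term is $\lesssim F(P)$. The intervals $[m(p_i),m(p_i^+)]$ are disjoint, and for $i<N$ they lie in $[m(P),\infty)$. Condition (C) bounds the sum over those $i<N$ for which the weight dropped by the factor $R$.

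For the remaining $i<N$ we have $G(p_i^+)>\eta/2$, so $F(p_i)\approx1/m(p_i^+)$. These masses are distinct powers of $2$, so this part of the sum is comparable to its largest term. This proves (16).

By Lemma 5, homogeneity and rounding, it now suffices to show that
$$\Psi(x)\approx1\tag{17}$$
for decreasing $x\in\mathbb R^n$ with coordinates in $2^{\mathbb Z/2}\cup\{0\}$ and $\eta/2\le\rho(x)\le\eta$.

### The upper bound in (17)

We first prove
$$\Psi(t1_k)\lesssim g(P)\qquad(P=(k,t)\in U).\tag{18}$$
Each atom $q=p^+$ falls under at least one of three cases. We use the three bounds in (4) in turn.

*Case 1: $q\lhd P$.* By (16), these atoms contribute at most $m(P)\nu\{q\lhd P\}\lesssim g(P)$.

*Case 2: $t_q\le t$ and $k_q\ge k$.* If $p$ lies in the cell $(r,l)$, its atom contributes $\lesssim kt2^l$. Here $2^r\lesssim a_k$ and $2^l\le M(2^rt)/t$. Summing over $l$ and then over $r$ gives
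$$\lesssim k\sum_{2^r\lesssim a_k}M(2^rt)\lesssim g(P).$$

*Case 3: $k_q=2^{-u}k$ and $m(q)=2^{-v}m(P)$, with $u,v\ge1$.* Put
$$Z(q)=\frac{g(q)}{\sqrt{m(q)}}=a_{k_q}\sqrt{k_q}\cdot\frac{M(a_{k_q}t_q)}{a_{k_q}t_q}.$$
The atom contributes $\lesssim\sqrt{m(P)}\,Z(q)$, so we need $\sum Z(q)\lesssim Z(P)$.

Let $j=\lfloor\min(u,v)/2\rfloor$, and let $q'$ have column $2^jk_q$ and mass $m(P)$. Then $t_{q'}\ge2^{j/2}t_q$. Hence $q'\in V$, and (A) gives $a_{k_{q'}}t_{q'}\gtrsim a_{k_q}t_q$. By (A) and (13),
$$Z(q)\lesssim2^{-\epsilon j}Z(q')\lesssim2^{-\epsilon\min(u,v)/2}Z(P).\tag{19}$$

Group the atoms with $u\le v$ according to $u$, and those with $v<u$ according to $v$. Within each group, the sum of $Z(q)$ is comparable to its largest term:

- For fixed $u$, the column is fixed. So only boundedly many $r$ occur, and $Z(q)\approx\sqrt{k_q}\,2^l$ with at most one atom for each $(r,l)$.
- For fixed $v$, the mass is fixed and $Z(q)=\sqrt{m(q)}F(q)$. Apply (16) at the atom of the group with the least $t_q$.

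Summing (19) over the groups completes the proof of (18).

For $x$ as in (17) and dyadic $k\ge k_0$, the point $(k,\max(x_k,e_k))$ lies in $U$. Subadditivity, (18) and (1) give
$$\Psi(x)\le\Psi(x_11_{k_0})+\sum_{k\in\mathbb D,\ k\ge k_0}\Psi\big(\max(x_k,e_k)1_k\big)\lesssim1.$$
For the first term we used $x_1\lesssim1$ and rescaled (18) at the fixed point $(k_0,e_{k_0})$.

### The lower bound in (17)

Let $\bar\nu$ be the image of $\nu\otimes s^{-2}ds$, $s\ge1$, under the map $((k,t),s)\mapsto(k,st)$.

Let $P\in U_n$, and let $p$ be the corner of its cell. If $q\lhd p$ and $s\ge t_P/t_p$, then $(k_q,st_q)\lhd P$. By (15),
$$\bar\nu\{q:q\lhd P\}\ge t_pF(p)/t_P\approx F(P).\tag{20}$$
Put
$$f(q)=\min\Big(m(q),\sum_i\min(t_q^2,x_i^2)\Big).$$
If $q\lhd P$, then $f(q)\ge f(P)$. So (5) and (20) give
$$\Psi(x)\gtrsim\int f\,d\bar\nu\gtrsim F(P)f(P)\qquad(P\in U_n).\tag{21}$$

Sums over $k$ below are dyadic. If $\sum_{k<k_0}g(k,x_k)\ge\eta/8$, then $x_1\gtrsim1$, and (21) at $(k_0,e_{k_0})$ finishes the proof.

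Otherwise let $J=\{k\ge k_0:x_k\ge e_k\}$. By (1), $\sum_{k\in J}g(k,x_k)\ge\eta/4$. Define
$$J_l=\{k\in J:2^l\le F(k,x_k)<2^{l+1}\},\qquad\mu_l=\sum_{k\in J_l}kx_k^2.$$
Then $\sum_l2^l\mu_l\gtrsim1$.

In each nonempty $J_l$ choose a weighted median $k_l$. This means that the elements $k\le k_l$, and also the elements $k\ge k_l$, carry mass at least $\mu_l/2$. For $t\ge x_{k_l}$,
$$\sum_i\min(t^2,x_i^2)\ge\sum_{k\in J_l,\ k\ge k_l}\frac k2x_k^2\ge\frac{\mu_l}4.$$
Let $P_l$ be the point in column $k_l$ with $\mu_l\le m(P_l)<2\mu_l$. Every point $P$ in this column from $(k_l,x_{k_l})$ up to $P_l$ satisfies $f(P)\ge m(P)/8$.

Suppose some $P_l\notin U$. The highest point $P$ of $U$ in column $k_l$ then lies in this range and has $G(P)>\eta/2$. So (21) gives $\Psi(x)\gtrsim g(P)\gtrsim1$.

Suppose instead that all $P_l\in U$. Apply (B) to $P_l$ and the points $(k,x_k)$ with $k\in J_l$, $k\le k_l$. This gives $F(P_l)\gtrsim2^l$. By (20), $\bar\nu\{f\ge\mu_l/8\}\ge c2^l$ for a constant $c>0$. Integrating the decreasing rearrangement of $f$ over the disjoint intervals $(c2^{l-1},c2^l)$ yields
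$$\Psi(x)\gtrsim\int f\,d\bar\nu\gtrsim\sum_l2^l\mu_l\gtrsim1.$$
This proves (17), and with it Theorem 2. ∎

## 6. Proof of Theorem 3

### The example

Let $D_r=\log r+4\log\log r$ for $r\ge r_0$, where $D_{r_0}\ge16$. Then
$$\sum_rD_r^2e^{-D_r}<\infty,\qquad\sum_rD_r^4e^{-D_r}=\infty.\tag{22}$$
Divide $[0,\infty)$ into consecutive intervals $I_r$ of length $3D_r^2$, and put $D(s)=D_r$ on $I_r$. Define a continuous function $\beta$ as follows:

- on the first third of $I_r$, it decreases linearly from $D_r^{-1/2}$ to $D_r^{-1}$;
- on the middle third, it is constant;
- on the last third, it increases linearly to $D_{r+1}^{-1/2}$;
- on $(-\infty,0]$, it is constant.

Then $0<\beta\le1/4$, and $|\beta'|\le D_r^{-5/2}\le\beta$ on $I_r$.

Let $v(s)=\int_0^s\beta$. Let $u$ be continuous with $u(0)=0$, with $u'(s)=\beta(s+D_r)$ on the first third of each $I_r$, and with $u'=0$ elsewhere. Define
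$$M^{-1}(e^{-\sigma})=e^{-(\sigma+v(\sigma))/2}\quad(\sigma\in\mathbb R),\qquad a_k=e^{-u(\log k)/2}.$$
At $e^{-\sigma}$, the derivatives of $M^{-1}$ and $(M^{-1})^2$ are $\frac12(1+\beta)e^{(\sigma-v)/2}$ and $(1+\beta)e^{-v}$. The first increases in $\sigma$ and the second decreases. So $M$ is convex and $M(\sqrt{\cdot})$ is concave.

If $s=\log k$ and $g(k,t)=e^{-d}$, then
$$\log F(k,t)=f(s,d):=v(s+d)-u(s).\tag{23}$$
For $0\le d\le D_r$, the function $f(\cdot,d)$ is nondecreasing on $I_r$. Over the middle third it increases by at least $1$.

### The space is 2-concave

For $k\in\mathbb D$ and $s=\log k$, put
$$g_k(m)=g(k,\sqrt{m/k}),\qquad\bar g_k(m)=\min\big(g_k(m),\,me^{f(s,D(s))}\big).$$
The function $\bar g_k$ is concave and increasing, and $\bar g_k\le g_k\le\bar g_k+e^{-D(s)}$. By (22), these errors are summable over $k\in\mathbb D$.

Let $\bar f(s,d)=f(s,\min(d,D(s)))$. The equation $\bar g_k(m)=e^{-d}$ is equivalent to $e^{-d}=me^{\bar f(s,d)}$. For $d\ge0$, the function $\bar f(\cdot,d)$ is nondecreasing and gains at least $1$ over each full interval $I_r$.

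We claim that, with $j$ ranging over $\mathbb D$,
$$\sum_{j\le k}m_j\le m,\quad\bar g_k(m)\le1\quad\Longrightarrow\quad\sum_{j\le k}\bar g_j(m_j)\lesssim\bar g_k(m).\tag{24}$$
Discard zero masses, and write $\bar g_k(m)=e^{-d}$ and $\bar g_j(m_j)=e^{-d_j}$. Monotonicity of $\bar f(\cdot,d)$ gives $\bar g_j(m)\le\bar g_k(m)$, so $d_j\ge d$.

Let $s=\log k\in I_r$ and $\omega=D_r^{-1/2}$. Let $n_j$ count the full intervals between $\log j$ and $s$. Since $\beta\le\omega$ on $[s,\infty)$,
$$\bar f(\log j,d_j)\le\bar f(s,d_j)-n_j\le\bar f(s,d)+\omega(d_j-d)-n_j.$$
Thus $\gamma_j=e^{d-d_j}$ satisfies $\gamma_j^{1+\omega}\le(m_j/m)e^{-n_j}$. Each value of $n_j$ occurs $O(D_r^2)$ times. By Hölder's inequality,
$$\sum_j\gamma_j\le\Big(\sum_je^{-n_j/\omega}\Big)^{\omega/(1+\omega)}\le(CD_r^2)^\omega\lesssim1.$$
This proves (24).

Next let $y\preceq x$ be decreasing vectors with $\rho(x)\le1/2$. Put $m_k=kx_k^2$, $\mu_1=y_1^2+y_2^2$, and $\mu_j=jy_{2j}^2$ for dyadic $j\ge2$. Then $\sum_{j\ge l}\mu_j\le\sum_{k\ge l}m_k$ for every $l\in\mathbb D$. Allocating mass from the largest $j$ downwards gives numbers $\mu_{jk}\ge0$ with
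$$\mu_j=\sum_{k\ge j}\mu_{jk},\qquad\sum_{j\le k}\mu_{jk}\le m_k.$$
By (1), subadditivity of $\bar g_j$, and (24),
$$\rho(y)\le3\sum_jg_j(\mu_j)\lesssim1+\sum_k\sum_{j\le k}\bar g_j(\mu_{jk})\lesssim1+\sum_kg_k(m_k)\lesssim1.$$
So (T) holds.

Given vectors $x^1,\dots,x^N$, put $y=(\sum_j((x^j)^*)^2)^{1/2}$. Concavity of $M(\sqrt{\cdot})$ gives $\sum_j\|x^j\|^2\le\|y\|^2$. Also $y\preceq(\sum_j|x^j|^2)^{1/2}$. Hence (T) gives 2-concavity.

### Condition (C) fails

Fix $R$ and $h$. By (22), there are arbitrarily large $r$ such that $h_k<D_r^4e^{-D_r}$ whenever $\log k\in I_r$. Take such an $r$, put $D=D_r$, and let $I$ be the first third of $I_r$.

On $I$, the quantity $c=v(s+D)-u(s)$ is constant. Consider a point $P$ with $s=\log k_P\in I$ and $g(P)=e^{z-D}$. By (23),
$$\log F(P)=c-\int_{s+D-z}^{s+D}\beta,\qquad L(P):=\log m(P)+D+c=z+\int_{s+D-z}^{s+D}\beta.$$
If $8\log D\le L(P)\le D/2$, then $L(P)/2\le z\le L(P)$. For large $r$, such a point is admissible and has $F(P)\le e^c$.

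Let $z_i=(2+3\log R)^i\sqrt D$ for $1\le i\le N$, where $N$ is maximal with $z_N\le D^{3/4}$. Then $N\to\infty$ as $r\to\infty$. Choose points $P_i=(k_i,t_i)$ and $P_i'=(k_i',t_i)$ with $\log k_i\in I$ and
$$\beta(\log k_i)=\frac{1+o(1)}{z_i},\qquad L(P_i)=z_i+O(1),\qquad\log\frac{k_i'}{k_i}=3z_i\log R+O(1).$$
Over a distance $2D$, the function $\beta$ changes by at most $2D^{-3/2}=o(1/z_i)$. Hence $\log k_i'\in I$, $F(P_i)\ge e^{c-2}$, and
$$u(\log k_i')-u(\log k_i)=(3+o(1))\log R.$$
In particular $a_{k_i'}\le a_{k_i}/R$. Since $L(P_i')=(1+3\log R)z_i+O(1)$, the mass intervals are disjoint.

Finally, choose $P$ in the last column with $\log k_P\in I$, with $L(P)=\sqrt D+O(1)$. Then $m(P)\le m(P_i)$ and $k_P\ge k_i$, so $t_P\le t_i$. All these points are admissible, but
$$\sum_iF(P_i)\ge e^{-2}N\,F(P).$$
So (C) fails, and Theorem 2 completes the proof. ∎

## 7. Proof of Theorem 4

Let $(\Lambda_i)$ be a sequence of positive integers in which every positive integer occurs infinitely often. Let $X$ be the completion of the finitely supported matrices under the norm
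$$\|x\|=\inf_{x=y+z}\Big\{\sum_{i,j}|y_{ij}|+\Big(\sum_i\Lambda_i^{1/3}\|z_i\|_2^{4/3}\Big)^{3/4}\Big\},$$
where $z_i$ is the $i$-th row of $z$. The matrix units form a normalized 1-unconditional basis.

For a vector $w$, put $A_w(\tau)=\sum_j\min(1,w_j^2/\tau^2)$. Note that $\int_0^\infty A_w(\tau)\,d\tau=2\|w\|_1$.

### Embedding into $L_p$ for $p<1$

Put $\chi_\Lambda(w)=\int_0^\infty\min(\Lambda\tau,A_w(\tau))\,d\tau$. We claim that, with absolute constants,
$$\chi_\Lambda(w)\approx\inf_{w=y+z}\big\{\|y\|_1+\Lambda^{1/3}\|z\|_2^{4/3}\big\}.\tag{25}$$
For the upper bound, use $A_{y+z}\le2A_y+2A_z$, the bound $\chi_\Lambda(y)\le2\|y\|_1$, and
$$\chi_\Lambda(z)\le\int_0^\infty\min(\Lambda\tau,\|z\|_2^2/\tau^2)\,d\tau=\tfrac32\Lambda^{1/3}\|z\|_2^{4/3}.$$
For the lower bound, let $w\ne0$ and choose $\tau_0$ with $A_w(\tau_0)=\Lambda\tau_0$. Let $z=w1_{\{|w|\le\tau_0\}}$. Then $\|z\|_2^2\le\Lambda\tau_0^3$, so
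$$\chi_\Lambda(w)\ge\tfrac12\Lambda\tau_0^2+\|w-z\|_1\ge\tfrac12\Lambda^{1/3}\|z\|_2^{4/3}+\|w-z\|_1.$$

Now define
$$\Omega(x)=\sum_i\int_0^\infty\Lambda_i\tau\Big[1-\exp\Big(-\frac1{\Lambda_i\tau}\sum_j\big(1-e^{-x_{ij}^2/\tau^2}\big)\Big)\Big]d\tau.$$
By (25), $\Omega(x)$ is equivalent to the convex function
$$\inf_{x=y+z}\Big\{\sum_{i,j}|y_{ij}|+\sum_i\Lambda_i^{1/3}\|z_i\|_2^{4/3}\Big\}.$$
This function lies in $[2^{-4/3},1]$ when $\|x\|=1$. For such $x$, therefore, $\Omega(tx)\lesssim t$ when $t\le1$, and $\Omega(tx)\gtrsim1$ when $t\ge1$.

By Schoenberg's theorem, if $\varphi\ge0$ is negative definite, then $e^{-\varphi}$ is positive definite and $1-e^{-\varphi}$ is negative definite. Hence $\Omega$ is negative definite and $e^{-\Omega}$ is positive definite. It is continuous on finite-dimensional subspaces.

The theorems of Bochner and Kolmogorov give a random array $\xi$ with $\mathbb Ee^{i\langle\xi,x\rangle}=e^{-\Omega(x)}$. For $0<p<1$ and finitely supported $x$ with $\|x\|=1$,
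$$\mathbb E|\langle\xi,x\rangle|^p=c_p\int_0^\infty\big(1-e^{-\Omega(tx)}\big)t^{-1-p}\,dt\approx_p1.$$
So $X$ embeds into $L_p$.

### No embedding into $L_1$

Suppose $\|x\|\le\|Tx\|_1\le D\|x\|$. Restrict to an $N\times N$ submatrix whose rows all have $\Lambda_i=N$. Let $f_{ij}\in L_1$ be the images of its matrix units, and write $f_i=(f_{ij})_j$.

For $1\le s,k\le N$, form a random set $E$ of entries as follows. Keep each row independently with probability $s/N$. In each kept row, keep each entry independently with probability $k/N$. Then
$$\mathbb E\|1_E\|\approx\min(sk,N^{1/4}s^{3/4}k^{1/2})=sk\min\Big(1,\frac N{sk^2}\Big)^{1/4}.\tag{26}$$
The upper bound is Jensen's inequality. For the lower bound, the Paley–Zygmund inequality shows that, with probability bounded below, $E$ has $\gtrsim s$ rows with at least $k/2$ entries each. By averaging, an indicator with exactly $s'$ rows of $k'$ entries has norm $\min(s'k',N^{1/4}s'^{3/4}k'^{1/2})$.

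By Khintchine's inequality,
$$\|1_E\|\le\int\Big(\sum_{(i,j)\in E}f_{ij}^2\Big)^{1/2}\le\sqrt2D\|1_E\|.$$
Write $2\sqrt u=\int_0^\infty\min(1,u/\tau^2)\,d\tau$. Apply (2) first across the rows and then within each row. This shows that the expectation of the middle term is equivalent, with absolute constants, to $sk\,\Phi(s,k)$, where
$$\Phi(s,k)=\iint\min\Big(\frac1{sk},B_k\Big)\,d\tau\,d\omega,\qquad B_k=\frac1N\sum_i\min\Big(\frac1k,\frac{A_{f_i(\omega)}(\tau)}N\Big).$$
The functions $B_k\ge0$ are nonincreasing in $k$, and
$$\iint B_1\le\frac2{N^2}\sum_{i,j}\|f_{ij}\|_1\le2D.\tag{27}$$

Let $R\ge2$ and $L\ge1$ be integers, and take $N=R^{2L}$. For $0\le l<L$, put $k=R^l$ and $s=N/k^2$. By (26), there are absolute constants $c,C>0$ with
$$\Phi(s,k)\ge c,\qquad\Phi(s/R,Rk)\le CDR^{-1/4}.$$
Fix $R$ so that the last bound is at most $c/2$. The pairs $(s,k)$ and $(s/R,Rk)$ have the same product, so
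$$\frac c2\le\Phi(s,k)-\Phi(s/R,Rk)\le\iint\big(B_{R^l}-B_{R^{l+1}}\big).$$
Summing over $l$ and using (27) gives $cL/2\le2D$. This is false for large $L$. ∎
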